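\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\Y}{\mathcal Y}
\newcommand{\A}{\mathcal A}
\newcommand{\cc}{\mathbf c}
\newcommand{\bH}{\mathbf H}
\newcommand{\bJ}{\mathbf J}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\title[NLKG multi-solitons with radiation]{Multi-solitons with arbitrary radiation for nonlinear Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the final state problem around sums of solitons for the nonlinear Klein-Gordon equation in $\R^{1+3}$, with the cubic nonlinearity or any smooth nonlinearity of cubic type. Given $N$ nondegenerate solitons with distinct velocities and \emph{any} finite energy solution of the linear equation, we construct a solution which behaves like their sum in $H^1\times L^2$ as $t\to+\infty$. The radiation need not be small, regular or localized. Internal modes and threshold resonances are allowed, and no Fermi golden rule is assumed. The main step is a bound on the energy that two solitons exchange through radiation, proved without decay estimates for the linearized flow.
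\end{abstract}

\maketitle

\section{Introduction}

This paper is about the large time behaviors that can be prescribed for real solutions of
\begin{equation}\label{NLKG}\tag{NLKG}
\partial_{tt}u-\Delta u+u-f(u)=0,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
The nonlinearity, with primitive $F(s)=\int_0^sf$, satisfies:
\begin{enumerate}
\item[(A)] $f\in C^\infty(\R)$, $f(0)=f'(0)=f''(0)=0$, and $f^{(n)}$ is bounded for each $n\ge3$.
\end{enumerate}
The model is $f(u)=u^3$. Other examples are $u^3/(1+u^2)$, and any smooth function which vanishes to third order at $0$ and equals $|u|^{p-1}u$, $1<p\le3$, outside a bounded neighborhood of $0$. We write $\vec u=(u,\partial_tu)$ and $\|\cdot\|$ for the norm of $\mathcal H=H^1\times L^2$. Since $f:H^1\to L^2$ is Lipschitz on bounded sets, \eqref{NLKG} is locally well-posed in $\mathcal H$, and solutions continue as long as they stay bounded. A \emph{free wave} is a solution $v$, with $\vec v\in C(\R,\mathcal H)$, of $\K v=0$, where $\K=\partial_{tt}-\Delta+1$.

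A \emph{bound state} is a nonzero $H^1$ solution of $-\Delta Q+Q=f(Q)$. It is smooth, and decays exponentially together with its derivatives. We consider bound states such that:
\begin{enumerate}
\item[(B)] the kernel of $L=-\Delta+1-f'(Q)$ is spanned by $\partial_1Q,\partial_2Q,\partial_3Q$.
\end{enumerate}
The ground states $\pm Q$ of the cubic equation have this property \cite{Kw,We}. For $|\beta|<1$, let $\gamma=(1-|\beta|^2)^{-1/2}$, let $\Lambda_\beta$ be the dilation by $\gamma$ in the direction of $\beta$, and set
\begin{equation}\label{R}
q=Q\circ\Lambda_\beta,\qquad R=(q,-\beta\cdot\nabla q).
\end{equation}
Then $R(x-\beta t)$ solves \eqref{NLKG}. It is the \emph{soliton} with profile $Q$ and velocity $\beta$.

The soliton resolution conjecture predicts that a bounded solution splits, for large times, into solitons and a free wave. We address the converse question: which sums of solitons and a free wave occur?

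When the free wave is zero, C\^ote and Mu\~noz \cite{CMu} proved that any ground states with distinct velocities occur, in every dimension and for all subcritical powers. C\^ote and Martel \cite{CM} extended this to arbitrary bound states; see also \cite{BGL} for complex solitary waves and \cite{Fr} for conditional uniqueness. For $f(u)=u^3$ in $\R^3$, Chen and Jendrej \cite{CJ} classified these pure multi-solitons. They also showed that a solution which stays near a sum of well separated ground states converges to a sum of solitons plus \emph{some} free wave. Their proof uses Strichartz estimates for the linearized flow, and hence the fact that $L$ has no eigenvalue in $(0,1]$ and no resonance at $1$. A nonzero radiation term was prescribed by C\^ote \cite{C1,C2} around sums of gKdV solitons, for radiation in weighted spaces, and by Gustafson, Nakanishi and Tsai \cite{GNT} around one small solitary wave of NLS. We know of no earlier such result for multi-solitons of \eqref{NLKG}.

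\begin{thm}\label{main}
Assume {\rm(A)}. Let $Q_1,\dots,Q_N$ be bound states satisfying {\rm(B)}, let $\beta_1,\dots,\beta_N$ be distinct velocities with $|\beta_j|<1$, and define $R_1,\dots,R_N$ by \eqref{R}. Let $v$ be any free wave.

Then there exist $T_0>0$, a solution $\vec u\in C([T_0,+\infty),\mathcal H)$ of \eqref{NLKG} and $C^1$ curves $y_1,\dots,y_N$ such that, as $t\to+\infty$,
\[
\dot y_j(t)\to\beta_j\qquad\text{and}\qquad
\Big\|\vec u(t)-\sum_{j=1}^NR_j(\cdot-y_j(t))-\vec v(t)\Big\|\to0 .
\]
\end{thm}

For the cubic equation, this says that every asymptotic state of the form found in \cite{CJ} is attained, whatever the size of the radiation. For general $f$, nothing is assumed on the positive spectrum of the operators $L$, or on their number of negative eigenvalues. In particular we need no Fermi golden rule \cite{SW}, and we do not need the solitons to be asymptotically stable in any sense.

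The theorem has two limitations. First, as in \cite{CJ}, the centers are only asymptotically uniform in velocity. The radiation pushes the solitons, and we do not expect $y_j(t)-\beta_jt$ to converge for a general $v$. For $v=0$, the results of \cite{CMu,CM} give prescribed shifts and an exponential rate. Second, one would like the same statement in every dimension $d$ and for all subcritical powers $p\ge1+4/d$. We do not prove this. Our argument uses $d=3$ and the smoothness of $f$, so the only pure power it covers is the cubic one.

Here is the plan of the proof. As in \cite{CMM,CMu}, we solve backward from a large time $S$, control the unstable directions by a topological argument, and let $S\to\infty$. However, a localized energy estimate loses a power of $S/t$, while a general free wave leaves the solitons at no definite rate. The loss has a physical origin. Backward in time the solitons approach each other, and a wave bouncing between them gains a Doppler factor at each reflection.

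We therefore split the solution as $w+\sum_ju_j$, where $w$ carries the radiation and $u_j$ consists of the $j$-th soliton and all the waves it produces. This is in the spirit of the channel decompositions for charge transfer models \cite{RSS}. The energy of $u_j$ in its own frame turns out to be almost conserved, up to the work done by the $u_k$, $k\ne j$. Two facts make this work summable in time. Whatever its internal state, a soliton can only absorb a passing wave at frequency and distance $O(t^\epsilon)$. And the waves which reach it from another soliton have velocities near a curve in $\R^3$, so they cannot focus on such a small region.

Three further ideas are borrowed. Spatial decay is derived from the Duhamel formula as in Tao \cite{Tao}. The splitting into incoming and outgoing waves goes back to Enss \cite{En}. Retarded estimates are obtained by a dyadic decomposition in time, as in \cite{CK}.

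\subsection*{Organization of this paper}
Section \ref{s2} collects the linear theory. In Section \ref{s3} we construct solutions on $[T_0,S]$ with bounds independent of $S$, assuming the interaction estimate of Proposition \ref{inter}. That estimate is proved in Section \ref{s4}, and Theorem \ref{main} in Section \ref{s5}.

\section{Spectral theory and linear estimates}\label{s2}

\subsection{Coercivity of the Hessian}
Fix $Q$ satisfying (B) and $|\beta|<1$. Let $(\cdot|\cdot)$ and $\langle\cdot|\cdot\rangle$ be the scalar products of $L^2$ and $L^2\times L^2$, and set
\[
\mathcal F(U)=\frac12\int\big(U_2^2+|\nabla U_1|^2+U_1^2-2F(U_1)\big)+\int U_2\,\beta\cdot\nabla U_1 .
\]
The soliton $R$ is a critical point of $\mathcal F$, and for $\|V\|\le1$,
\begin{equation}\label{taylor}
\mathcal F(R+V)=\mathcal F(R)+\tfrac12\langle\bH V|V\rangle+O(\|V\|^3),
\end{equation}
where
\[
\bH=\begin{pmatrix}-\Delta+1-f'(q)&-\beta\cdot\nabla\\ \beta\cdot\nabla&1\end{pmatrix}.
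\quad\text{We also set}\quad
\bJ=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Let $(\mathsf e_\ell)_{1\le\ell\le m}$ be an orthonormal basis of the negative subspace of $L$, with $L\mathsf e_\ell=-\gamma^2\nu_\ell^2\mathsf e_\ell$ and $\nu_\ell>0$. A direct computation (\cite[Lemma 1]{CM}) shows that the smooth, exponentially decaying functions
\[
Y_\ell^\pm(x)=e^{\mp\gamma^2\nu_\ell\beta\cdot x}\big(\mathsf e_\ell,\,-\gamma\beta\cdot\nabla\mathsf e_\ell\pm\gamma^2\nu_\ell\mathsf e_\ell\big)(\Lambda_\beta x)
\]
satisfy $\bJ\bH Y^\pm_\ell=\pm\nu_\ell Y^\pm_\ell$. For $V\in\mathcal H$, put $a^\pm=(\langle V|\bH Y_\ell^\mp\rangle)_\ell\in\R^m$. The next lemma is a variant of the coercivity results of \cite{CMu,CM}.

\begin{lem}\label{coer}
If $(V_1|\nabla q)=0$, then $\langle\bH V|V\rangle\ge c\|V\|^2-C(|a^+|^2+|a^-|^2)$. Moreover, there is a linear map $\mathcal E:\R^m\to(C_c^\infty)^2$ such that $V=\mathcal Eb$ satisfies $(V_1|\nabla q)=0$, $a^+=0$ and $a^-=b$.
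\end{lem}

\begin{proof}
We have $\langle\bH V|V\rangle=(\tilde LV_1|V_1)+\|V_2+\beta\cdot\nabla V_1\|_{L^2}^2$, where $\tilde L$ is conjugate to $L$ by $\Lambda_\beta$. So this form is coercive up to a compact perturbation, has index $m$, and has kernel spanned by the $\partial_iR$. It vanishes identically on the span of the $Y^+_\ell$, and on the span of the $Y_\ell^-$, because $\bJ$ is antisymmetric. The $Y_\ell^\pm$ and $\partial_iR$ are linearly independent.

Suppose that $a^\pm=0$ and $\langle\bH V|V\rangle\le0$. The form is nonpositive on the span of $V$, the $Y^+_\ell$ and the $\partial_iR$, so this span has dimension at most $m+3$. Hence $V\in\operatorname{Span}(Y^+_\ell,\partial_iR)$. Likewise $V\in\operatorname{Span}(Y^-_\ell,\partial_iR)$. Thus $V\in\ker\bH$, and $(V_1|\nabla q)=0$ forces $V=0$. The inequality follows by weak compactness. The second statement holds because the linear forms $a^\pm_\ell$ and $(V_1|\partial_iq)$ are independent, as one sees by testing first on the $\partial_iR$.
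\end{proof}

By the implicit function theorem, any $U$ close to a translate of $R$ can be \emph{modulated}: there is a unique nearby $y$, depending smoothly on $U_1\in L^2$, such that $V=U(\cdot+y)-R$ satisfies $(V_1|\nabla q)=0$.

\subsection{The free equation}
Let $\omega=(1-\Delta)^{1/2}$. The group velocity of $e^{-it\omega}$ is $\cc(\xi)=\xi/\langle\xi\rangle$. Fix a smooth radial function $\mathsf p$ on $\R^3$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $P_{\le\lambda}$ have symbol $\mathsf p(\xi/\lambda)$, let $P_{>\lambda}=1-P_{\le\lambda}$, and let $P_\lambda$, $\lambda=1,2,4,\dots$, be the dyadic pieces, with $P_1=P_{\le1}$. Fourier multipliers are identified with their symbols, and $L^p_IL^q=L^p(I,L^q(\R^3))$.

We use the standard dispersive estimate, and the endpoint Strichartz estimate $e^{it\omega}:L^2\to L^2_tB^{-5/6}_{6,2}$ (see \cite{MNO}) combined with Sobolev embedding:
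\begin{gather}
\|e^{it\omega}P_\lambda\|_{L^1\to L^\infty}\lesssim\lambda^3(1+\lambda|t|)^{-1}(1+|t|/\lambda)^{-1/2},\label{disp}\\
\|e^{it\omega}\varphi\|_{L^2L^8}\lesssim\|\omega^{23/24}\varphi\|_{L^2}.\label{str}
\end{gather}
Products are estimated by H\"older's inequality
\begin{equation}\label{hol}
\|h_1h_2h_3\|_{L^1L^2}\le\|h_1\|_{L^2L^8}\|h_2\|_{L^\infty L^4}\|h_3\|_{L^2L^8},
\end{equation}
and (A) gives $|f(s)-f(s')|\lesssim(s^2+s'^2)|s-s'|$. Finally, let $\mathsf m$ be a symbol of order $0$ and $|x|+|t|\ge1$. If $|x+t\cc(\xi)|\gtrsim|x|+|t|$ on the support of $\mathsf m$, then integration by parts gives, for all $n$,
\begin{equation}\label{nonst}
\Big|\int e^{i(x\cdot\xi+t\langle\xi\rangle)}\mathsf m(\xi)\,d\xi\Big|\lesssim_n(|x|+|t|)^{-n}.
\end{equation}

Now let $v$ be the free wave of Theorem \ref{main}. By \eqref{str}, \eqref{hol} and a contraction argument near $t=+\infty$, there is a solution $w$ of \eqref{NLKG} on some interval $[T_1,\infty)$ with
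\begin{equation}\label{w}
w\in L^2L^8,\quad f(w)\in L^1L^2,\quad \|\vec w(t)-\vec v(t)\|\to0,\quad \|w(t)\|_{L^4}\to0 .
\end{equation}
The last property follows from \eqref{disp} and density. We will increase $T_1$ when needed.

\section{Construction of approximate solutions}\label{s3}

An index $j$ refers to the objects of Section \ref{s2} for $(Q_j,\beta_j)$. Constants may depend on the data of Theorem \ref{main}, but never on $S$.

\begin{prop}\label{approx}
There exist $T_0$, $C$ and a nonincreasing function $\delta(t)\to0$ with the following property. For every $S>T_0$, there are a solution $u$ of \eqref{NLKG} on $[T_0,S]$ and $C^1$ curves $y_j$ such that, on $[T_0,S]$,
\[
\Big\|\vec u-\vec w-\sum_jR_j(\cdot-y_j)\Big\|+\sum_j\Big(|\dot y_j-\beta_j|+\Big|\frac{y_j}t-\beta_j\Big|\Big)\le C\delta(t).
\]
\end{prop}

\subsection{The topological argument}
Choose $c_0>0$ such that the closed balls $B(\beta_j,10c_0)$ are disjoint and lie in the open unit ball. Take a smooth partition of unity $(\tilde\chi_j)_{1\le j\le N}$ of $\R^3$, with $\tilde\chi_j=1$ on $B(\beta_j,4c_0)$ and $\nabla\tilde\chi_j$ compactly supported. Set $\chi_j(t,x)=\tilde\chi_j(x/t)$.

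We use final data of the form
\begin{equation}\label{data}
\vec u_j(S)=(R_j+\mathcal E_jb_j)(\cdot-y_j(S)),\qquad \vec u(S)=\vec w(S)+\sum_j\vec u_j(S),
\end{equation}
with $|b_j|\le1$. Let $u$ be the corresponding solution of \eqref{NLKG}, and define $u_j$ by the linear equation
\begin{equation}\label{uj}
\K u_j=G_j:=\chi_j\big(f(u)-f(w)\big).
\end{equation}
Then $u=w+\sum_ju_j$. We modulate each $u_j$ separately:
\[
V_j(t)=\vec u_j(t,\cdot+y_j(t))-R_j,\qquad (V_{j,1}|\nabla q_j)=0 .
\]
Dropping the index $j$ on $V,R,q,y,\beta,\bH$, we obtain
\begin{align*}
\partial_tV={}&\bJ\bH V+(\dot y-\beta)\cdot\nabla(R+V)\\
&+\big(0,\ f(q+V_1)-f(q)-f'(q)V_1+(G_j-f(u_j))(\cdot+y)\big).
\end{align*}
Test the first component against $\nabla q$, and the whole equation against $\bH Y_\ell^\mp$. As long as $V_j$ is small, this yields
\begin{gather}
|\dot y_j-\beta_j|\le C_0\|V_j\|,\label{mod1}\\
|\dot a^\pm_{j,\ell}\mp\nu_{j,\ell}a^\pm_{j,\ell}|\lesssim\|V_j\|^2+\|G_j-f(u_j)\|_{L^{4/3}}.\label{mod2}
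\end{gather}
The construction rests on the following almost conservation law.

\begin{prop}\label{cons}
There exist $\eta>0$, $T_1$ and a continuous nonincreasing function $e(t)>0$, tending to $0$, with the following property. Let $T_1\le T_*\le S$, and let the final data be as in \eqref{data}. Suppose that on $[T_*,S]$, for all $j$,
\begin{equation}\label{boot}
\|V_j(t)\|\le\eta,\qquad|\dot y_j(t)-\beta_j|\le\eta,\qquad|y_j(t)-\beta_jt|\le\eta t .
\end{equation}
Then for all $j$ and $t\in[T_*,S]$,
\[
|\mathcal F_j(\vec u_j(t))-\mathcal F_j(\vec u_j(S))|+\|G_j(t)-f(u_j(t))\|_{L^{4/3}}\le e(t).
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{approx}, assuming Proposition \ref{cons}]
Extend $e$ by a constant to $(0,T_1]$ and set $\delta(t)=\int_0^1e(st)^{1/3}s^{-1/2}ds$. Then $\delta$ is $C^1$, tends to $0$, and
\[
e\le\delta^3,\qquad-\delta/(2t)\le\dot\delta\le0 .
\]
Let $C_1=4NC_0$, $a^\pm=(a_j^\pm)_j$, and
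\[
p(t)=\Big(\delta^{-3/2}a^-,\ \frac{(y_j-\beta_jt)_j}{C_1t\delta}\Big).
\]
Let $\mathbb B$ be the product of the closed Euclidean unit balls of the two factors. Each value $p(S)\in\mathbb B$ determines final data \eqref{data}, with $a^+(S)=0$ and $\|V_j(S)\|\lesssim\delta(S)^{3/2}$. Let $T_*\in[T_0,S]$ be the infimum of the times $T\ge T_0$ such that, on $[T,S]$, the solution exists, $\|V_j\|\le\delta$ for all $j$, and $p\in\mathbb B$. For $T_0$ large, \eqref{mod1} shows that \eqref{boot} holds on $[T_*,S]$.

Integrating \eqref{mod2} backward from $S$ gives $|a^+|\lesssim\delta^2$. Then \eqref{taylor}, Lemma \ref{coer} and Proposition \ref{cons} give $\|V_j\|^2\lesssim\delta^3$. So $\|V_j\|\le\delta/2$ if $T_0$ is large. Consequently, if $T_*>T_0$, then $p(T_*)\in\partial\mathbb B$.

The boundary is crossed transversally. Indeed, let $\nu=\min\nu_{j,\ell}$. At a time when $|a^-|=\delta^{3/2}$, \eqref{mod2} gives
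\[
\frac d{dt}\big(\delta^{-3}|a^-|^2\big)\le-2\nu+C\delta^{1/2}+\frac3{2t}<0 .
\]
At a time when $|(y_j-\beta_jt)_j|=C_1t\delta$, \eqref{mod1} gives
\[
\frac d{dt}\big(|(y_j-\beta_jt)_j|-C_1t\delta\big)\le NC_0\delta-\tfrac12C_1\delta<0 .
\]
Suppose that $T_*>T_0$ for every $p(S)\in\mathbb B$. By transversality and continuity of the flow, $T_*$ depends continuously on $p(S)$, and equals $S$ when $p(S)\in\partial\mathbb B$. Then $p(S)\mapsto p(T_*)$ is a continuous retraction of $\mathbb B$ onto its boundary, which contradicts Brouwer's theorem. Hence $T_*=T_0$ for some final data.
\end{proof}

\subsection{Bootstrap estimates}
From here to the end of Section \ref{s4}, we assume \eqref{boot}. The constant $\eta\le c_0$ is chosen small, and then $T_1$ large. Put $r_j=|x-y_j(t)|$. On the support of $\chi_j$ we have $r_k\ge3c_0t$ for $k\neq j$, and on the support of $1-\chi_j$ we have $r_j\ge3c_0t$.

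It is convenient to extend $u_j$ to $t\ge S$ by multiplying $u_j(S)+(t-S)\partial_tu_j(S)$ by a fixed cutoff in $t-S$, equal to $1$ near $0$ and vanishing for $t\ge S+1$. There we set $G_j=\K u_j$ and $\dot y_j=\beta_j$, so that $|G_j|+|\nabla G_j|\lesssim e^{-cr_j}$ for $t>S$. For all $t\ge T_*$,
\begin{equation}\label{duh}
u_j(t)=\int_t^\infty\frac{\sin((s-t)\omega)}\omega G_j(s)\,ds,\qquad
\|\vec u_j\|+\|G_j\|_{L^2}+\|G_j\|_{W^{1,1}}\lesssim1 .
\end{equation}
The right-hand side of \eqref{disp} has time integral $O(\lambda^2\log2\lambda)$, and $\|\omega^{-1}P_\lambda G_j\|_{L^1}\lesssim\lambda^{-2}$. Therefore
\begin{equation}\label{amp}
\|P_{\le\lambda}u_j(t)\|_{L^\infty}\lesssim\log^2(2\lambda),\qquad\lambda\ge1 .
\end{equation}
Also, \eqref{str} and \eqref{duh} give $\|u_j\|_{L^2_JL^8}\lesssim1$ for $|J|\le1$.

\begin{lem}[Decay away from the solitons]\label{decay}
Let $\rho\ge1$, and let $J\subset[T_*,\infty)$ be an interval with $|J|\le\rho\le\inf J$. Then
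\[
\|\one_{r_j\ge\rho}u_j\|_{L^\infty_JL^4}+\|\one_{r_j\ge\rho}G_j\|_{L^1_JL^2}\lesssim\rho^{-1/24},\qquad
\|\one_{r_j\ge\rho}u_j\|_{L^2_JL^8}\lesssim1 .
\]
\end{lem}

\begin{proof}
\textbf{Step 1.} Let $U=u-w$ and $\mathrm d=\min_jr_j$. We may assume $\|w\|_{L^2L^8}\le\eta$. We claim that for $\rho\ge\rho_0(\eta)$, $J\subset[T_*,S]$ and $|J|\le\rho/4$,
\begin{equation}\label{Usmall}
\|\one_{\mathrm d\ge\rho}U\|_{L^2_JL^8}\le C\eta,
\end{equation}
with $C$ independent of $\eta$. Let $t'=\sup J$ and
\[
D=\{(t,x):t\in J,\ \mathrm d(t',x)\ge\rho/2+t'-t\}.
\]
This set contains the part of $\{\mathrm d\ge\rho\}$ with $t\in J$, and $\mathrm d\ge\rho/2$ on it. On $\{\mathrm d\ge\rho/4\}$, the energy norm of $\vec U$ and the $L^4$ norm of $U$ are $O(\eta)$. Cut off the data at time $t'$, and use finite speed of propagation, \eqref{str} and \eqref{hol}. We find that $A=\|\one_DU\|_{L^2L^8}$ satisfies $A\le C\eta+C\eta(\eta^2+A^2)$. A continuity argument gives \eqref{Usmall}.

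\textbf{Step 2.} Let $M(\rho)$ be the supremum of $\|\one_{r_j\ge\rho}u_j(t)\|_{L^4}$ over all $j$ and all $t\ge\max(T_*,\rho/c_0)$. Take such a $t$, with $\rho\ge2\rho_0$, and put $J=[t,t+\rho/8]$. For times in $J\cap[T_*,S]$, we have $\mathrm d\ge\rho/2$ on the support of $\one_{r_j\ge\rho/2}G_j$. By \eqref{hol} and \eqref{Usmall},
\begin{equation}\label{Gsmall}
\|\one_{r_j\ge\rho/2}G_j\|_{L^1_JL^2}\le C\eta^2M(\rho/2)+Ce^{-c\rho}.
\end{equation}
By finite speed of propagation, this bounds the contribution of $s\in J$ in \eqref{duh} to $\|\one_{r_j\ge\rho}u_j(t)\|_{L^4}$.

The contribution $h$ of $s\ge t+\rho/8$ is the free evolution of $\vec u_j(t+\rho/8)$, so $\|h\|_{H^1}\lesssim1$. By \eqref{disp}, $\|P_{\le\lambda}h\|_{L^\infty}\lesssim\lambda^{5/2}\rho^{-1/2}$. With $\lambda=\rho^{1/6}$ we get
\[
\|h\|_{L^4}\lesssim\lambda^{5/4}\rho^{-1/4}+\lambda^{-1/4}\lesssim\rho^{-1/24}.
\]
Thus $M(\rho)\le C\rho^{-1/24}+C\eta^2M(\rho/2)$. Since $M$ is bounded and $\eta$ is small, $M(\rho)\lesssim\rho^{-1/24}$.

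This proves the $L^4$ bound, and \eqref{Gsmall} gives the bound on $G_j$. Here one replaces $\rho$ by $c_0\rho$ and splits $J$ into boundedly many intervals; bounded values of $\rho$ are covered by \eqref{duh}. The $L^2L^8$ bound then follows from \eqref{str} and finite speed of propagation.
\end{proof}

Let $\alpha=1/100$. We call $\{r_j\le t^{1-\alpha}\}$ the \emph{$j$-th tube}, and write $G_j=G_j^{\rm in}+G_j^{\rm out}$ for the parts of $G_j$ inside and outside it. Cut each dyadic interval $[T,2T]$ into $O(T^\alpha)$ intervals of length at most $T^{1-\alpha}$. Lemma \ref{decay} gives
\begin{equation}\label{out}
\|G_j^{\rm out}\|_{L^1_{[T,\infty)}L^2}\lesssim T^{-\alpha},\qquad T\ge T_* .
\end{equation}

Let $X_j=\partial_t+\beta_j\cdot\nabla$. The integral $\int(\K u_j\,X_jh+\K h\,X_ju_j)\,dx$ is the time derivative of a bounded bilinear form in $(\vec u_j,\vec h)$, by conservation of the free energy and momentum. So on any interval $I\subset[T_*,S]$,
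\begin{equation}\label{bil}
\Big|\int_I\!\int G_j\,X_jh\Big|\lesssim\|\vec h\|_{L^\infty_I\mathcal H}+\|\K h\|_{L^1_IL^2}.
\end{equation}
This gives no smallness when $h=u_k$. For that case we have the following estimate, proved in Section \ref{s4}.

\begin{prop}[Interaction estimate]\label{inter}
There is $\sigma>0$ such that, for $j\ne k$ and $I=[T,t_1]\subset[T_*,S]$ with $t_1\le(1+c_0)T$,
\[
\Big|\int_I\!\int G_j\,X_ju_k\Big|\lesssim T^{-\sigma}.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{cons}, assuming Proposition \ref{inter}]
We have
\[
G_j-f(u_j)=\chi_j\big(f(u)-f(u_j)\big)-\chi_jf(w)-(1-\chi_j)f(u_j).
\]
By Lemma \ref{decay}, its $L^{4/3}$ norm is $O(\|w(t)\|_{L^4}+t^{-1/24})$.

Next, $\frac d{dt}\mathcal F_j(\vec u_j)=\int(G_j-f(u_j))X_ju_j$. Let $h=u-u_j$ and $\Phi=F(u)-F(u_j)-F(h)$, so that $|\Phi|\lesssim|u_jh|(u_j^2+h^2)$. Since
\[
X_j\Phi=(f(u)-f(u_j))X_ju_j+(f(u)-f(h))X_jh,
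\]
we obtain
\begin{align*}
\frac d{dt}\Big(\mathcal F_j(\vec u_j)-\int\chi_j\Phi\Big)={}&-\int G_jX_jh-\int(X_j\chi_j)\Phi+\int\chi_j\big(f(h)-f(w)\big)X_jh\\
&-\int\big(\chi_jf(w)+(1-\chi_j)f(u_j)\big)X_ju_j .
\end{align*}
By Lemma \ref{decay},
\[
\int\chi_j|\Phi|\lesssim\|w(t)\|_{L^4}+t^{-1/24},\qquad\int|X_j\chi_j||\Phi|\lesssim t^{-1-1/24}.
\]
By the same lemma and \eqref{hol}, summed over dyadic intervals, $\chi_j(f(h)-f(w))$ and $(1-\chi_j)f(u_j)$ are $O(t^{-1/24})$ in $L^1_{[t,S]}L^2$. Also $f(w)\in L^1L^2$.

Only $\int_t^S\!\int G_jX_jh$ remains, where $h=w+\sum_{k\ne j}u_k$. Summing Proposition \ref{inter} over a geometric sequence of intervals, the $u_k$ contribute $O(t^{-\sigma})$. Let $v'$ be a free wave with Schwartz data. Apply \eqref{bil} to $w-v'$, and use $\|G_j\|_{L^1}\lesssim1$ with \eqref{disp} for $v'$:
\[
\Big|\int_t^S\!\!\int G_jX_jw\Big|\lesssim\sup_{s\ge t}\|\vec w(s)-\vec v'(s)\|+\|f(w)\|_{L^1_{[t,\infty)}L^2}+C(v')t^{-1/2}.
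\]
By \eqref{w} and density, the infimum over $v'$ of the right-hand side tends to $0$ as $t\to\infty$. All these bounds are independent of $S$ and $T_*$, so they admit a common majorant $e(t)$.
\end{proof}

\section{Interaction between two solitons}\label{s4}

Fix $j\ne k$ and $I=[T,t_1]$ as in Proposition \ref{inter}. We write $\beta,y,r,X,G,\phi$ for $\beta_j,y_j,r_j,X_j,G_j,u_j$. In this section $G$ and $\phi$ are restricted to $I$ and extended by zero, and $y$ is continued outside $I$ with velocity $\beta$. Set
\[
\epsilon=\alpha/40,\qquad\varrho=T^\epsilon,\qquad n_0=\lceil50/\epsilon\rceil .
\]
A quantity is \emph{negligible} if it is $O(T^{-n})$ for every $n$. The letter $\sigma$ denotes positive absolute constants.

\subsection{A space of source terms}
A wave with velocity different from $\beta$ crosses the region $r\le2\rho$ once, in a time $O(\rho)$. This suggests the following norms. For dyadic $\rho\ge1$, and $H$ supported in $r\le2\rho$, set
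\[
\|H\|_{\Y_\rho}^2=\sum_{n\in\mathbb Z}\|H\|^2_{L^1_{[n\rho,(n+1)\rho]}L^2}.
\]
Let $\|H\|_\Y$ be the infimum of $\|H_0\|_{L^1L^2}+\sum_\rho\|H_\rho\|_{\Y_\rho}$ over all decompositions $H=H_0+\sum_\rho H_\rho$ with $H_\rho$ supported in $r\le2\rho$. Also let
\[
\|h\|_\A=\sup_{1\le\rho\le T}\ \sup_{|J|\le\rho}\|\one_{r\ge\rho-1}h\|_{L^2_JL^8}.
\]
Both norms are monotone in the absolute value of the function. Split space into the $O(\log T)$ dyadic annuli $\rho-1\le r<2\rho-1$ and the region $r\gtrsim T$. Then \eqref{hol} gives, for functions supported in $0\le t\le3T$,
\begin{equation}\label{tri}
\|h_1h_2h_3\|_\Y\lesssim\log T\,\|h_1\|_\A\|h_2\|_{L^\infty L^4}\|h_3\|_{L^2L^8}.
\end{equation}

Translation by $z\in\R^{1+3}$ has norm $O(\langle z\rangle^{1/2})$ on $\Y$ and on $\A$. Hence convolution with a rapidly decaying measure is bounded on these spaces, as it is on $L^pL^q$. Such a convolution $\Theta$ is also \emph{almost local}: for $\rho\ge T^{\epsilon/2}$, the operator $\one_{r\ge\rho}\Theta\one_{r\le\rho/2}$ has negligible norm. If $\Theta$ is applied to a function supported in $I$, the part of the result outside $0\le t\le3T$ is negligible. We discard such parts without further comment.

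\begin{lem}\label{lin}
Let $\mathsf m$ be a symbol of order $0$ supported where $|\cc(\xi)-\beta|\ge c$, and let $\eta\le c/2$. Then
\begin{equation}\label{lin1}
\Big\|\int e^{is\omega}\mathsf mH(s)\,ds\Big\|_{L^2}\lesssim\|H\|_\Y .
\end{equation}
If $H$ is supported in $0\le t\le3T$, then
\begin{equation}\label{lin2}
\Big\|\int_{\pm(s-t)>0}e^{i(s-t)\omega}\omega^{-23/24}\mathsf mH(s)\,ds\Big\|_{L^2L^8}\lesssim\log T\,\|H\|_\Y .
\end{equation}
\end{lem}

\begin{proof}
For $H\in L^1L^2$, use Minkowski's inequality and \eqref{str}. So let $H\in\Y_\rho$. For each interval $J=[n\rho,(n+1)\rho]$, let $\varphi_J=\int_Je^{is\omega}\mathsf mH$ and $N_J=\|H\|_{L^1_JL^2}$, so that $\|\varphi_J\|_{L^2}\lesssim N_J$.

If $(s,x)$ and $(s',x')$ lie in $\{r\le2\rho\}$, then on the support of $\mathsf m$,
\[
|x'-x+(s-s')\cc(\xi)|\ge\tfrac c2|s-s'|-4\rho .
\]
By \eqref{nonst}, $|(\varphi_J|\varphi_{J'})|\lesssim\rho^3\operatorname{dist}(J,J')^{-10}N_JN_{J'}$ when $\operatorname{dist}(J,J')\ge16\rho/c$. Schur's test gives \eqref{lin1}.

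For \eqref{lin2}, pairs $(s,t)$ in the same interval $J$ are handled by Minkowski's inequality and \eqref{str}, summing the squares over $J$. Next, fix $n\ge1$ and consider the pairs lying in opposite halves of a dyadic interval of length $2^n\rho$. Apply \eqref{lin1} and \eqref{str} on each such interval, and sum the squares. These pairs contribute $O(\|H\|_{\Y_\rho})$. After $O(\log T)$ values of $n$, the support of $H$ meets only $O(1)$ intervals of length $2^n\rho$. The remaining pairs are then covered by $O(1)$ further applications of \eqref{lin1} and \eqref{str}.
\end{proof}

\subsection{High frequencies}
Let $g=\chi_j(u-u_j)$ on $I$. We have $|\partial\chi_j|\lesssim1/T$, and $\chi_jG_l=\chi_jG_l^{\rm out}$ for $l\ne j$. Thus $\|\vec g\|_{L^\infty\mathcal H}+\|\K g\|_{L^1L^2}\lesssim1$ on $I$. With \eqref{str} and Lemma \ref{decay}, we get for $\lambda\ge1$ and $1\le\rho\le T$
\begin{equation}\label{facts}
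\begin{gathered}
\|\phi\|_\A+\|g\|_{L^2L^8}\lesssim1,\qquad\|P_{>\lambda}g\|_{L^2L^8}\lesssim\lambda^{-1/24},\\
\|\one_{r\ge\rho}\phi\|_{L^\infty L^4}\lesssim\rho^{-1/24}.
\end{gathered}
\end{equation}
Moreover,
\begin{equation}\label{GN}
\|G-f(\phi+g)+f(g)\|_{L^1L^2}\lesssim T^{-1/24}.
\end{equation}
Indeed, where $\chi_j=1$ this function equals $f(g)-f(w)$, with $g-w=\sum_{l\ne j}u_l$. Elsewhere $r\ge3c_0T$, and we bound $G$ and $f(\phi+g)-f(g)$ separately. In both regions, Lemma \ref{decay} and \eqref{hol} apply.

\begin{lem}\label{high}
We have $\|P_{>\varrho}G\|_\Y\lesssim T^{-\sigma}$.
\end{lem}

\begin{proof}
Let $A(\lambda)=\|P_{>\lambda}\phi\|_{L^2L^8}$ and $B(\lambda)=\|P_{>\lambda}G\|_\Y$, and take $T^{\epsilon/2}\le\lambda\le T^\epsilon$. For $|\xi|\ge\lambda/2$ we have $|\cc(\xi)-\beta|\ge c_0$. Use Duhamel's formula from time $t_1$, and \eqref{lin2} with $\mathsf m=\lambda^{1/24}\omega^{-1/24}P_{>\lambda/2}$:
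\begin{equation}\label{h1}
A(\lambda)\lesssim\lambda^{-1/24}\big(1+\log T\,B(\lambda)\big).
\end{equation}

Let $\vartheta=\epsilon/(2n_0+4)$, $\mu=\lambda T^{-\vartheta}$, $\phi_0=P_{\le\mu}\phi$ and $g_0=P_{\le T^\vartheta}g$. Let $h$ be either $\phi_0+g_0$ or $g_0$. It has frequencies at most $2\mu$. By \eqref{amp} and Bernstein's inequality, $\|h\|_{L^\infty}\lesssim T^{\vartheta/2}$. The chain rule and (A) then give
\[
\|\nabla^nf(h)\|_{L^2}\lesssim_n\mu^nT^{\vartheta(n+3)/2}.
\]
As $\mu/\lambda=T^{-\vartheta}$, it follows that $P_{>\lambda}f(h)$ is negligible in $L^1L^2$.

The difference between $f(\phi+g)-f(g)$ and $f(\phi_0+g_0)-f(g_0)$ is at most
\[
C\big(|\phi|+|\phi_0|+|g|+|g_0|\big)^2\big(|\phi-\phi_0|+|g-g_0|\big).
\]
By \eqref{tri}, \eqref{facts} and \eqref{GN},
\begin{equation}\label{h2}
B(\lambda)\lesssim\log T\,\big(T^{-\vartheta/24}+A(\lambda T^{-\vartheta})\big).
\end{equation}
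Together, \eqref{h1} and \eqref{h2} give $A(\lambda)\lesssim T^{-\epsilon/50}(1+A(\lambda T^{-\vartheta}))$. We also have the trivial bound $A\lesssim T^{1/2}$. Iterating $n_0$ times from $\lambda=T^{\epsilon-\vartheta}$ yields $A(T^{\epsilon-\vartheta})\lesssim T^{-\epsilon/50}$. Insert this in \eqref{h2} with $\lambda=\varrho$.
\end{proof}

\subsection{Fast waves away from the soliton}
We have no decay in time for the part of $\phi$ which travels with the soliton. We now show that, away from the center, this part does not generate waves moving at a different velocity.

Let $(\tau,\xi)$ be dual to $(t,x)$. Let $\Sigma_\kappa$ be the space-time multiplier $\mathsf p((\xi+\beta\tau)/\kappa)$, and $\Pi_\kappa=1-\Sigma_\kappa$. Thus $\Sigma_\kappa h$ is the average of $h(t-\beta\cdot z,x-z)$ against a Schwartz function of $z\in\R^3$. On the characteristic set $\tau=-\langle\xi\rangle$,
\begin{equation}\label{shell}
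\xi+\beta\tau=\langle\xi\rangle(\cc(\xi)-\beta).
\end{equation}
Let $\theta(t)\in[0,1]$ be a cutoff supported in $I$, with uniformly bounded derivatives, and equal to $1$ at the points of $I$ at distance at least $1$ from its endpoints. If $|I|<2$, take $\theta=0$. Put $\tilde\phi=\theta\phi$. Then
\begin{equation}\label{cut}
\K\tilde\phi=\theta G+E,\qquad\|E\|_{L^1L^2}+\|E\|_{L^2L^2}\lesssim1 .
\end{equation}

\begin{lem}\label{fast}
Let $\kappa_0=c_0/4$. If $\eta$ is small enough, then
\[
\|\one_{r\ge\varrho/2}\Pi_{\kappa_0}\tilde\phi\|_{L^2L^8}\lesssim\log T,\qquad
\|\one_{r\ge\varrho/2}\Pi_{\kappa_0}(\theta G)\|_\Y\lesssim T^{-\sigma}.
\]
\end{lem}

\begin{proof}
Set
\[
A(\kappa,\rho)=\|\one_{r\ge\rho}\Pi_\kappa\tilde\phi\|_{L^2L^8},\qquad B(\kappa,\rho)=\|\one_{r\ge\rho}\Pi_\kappa(\theta G)\|_\Y,
\]
and $M=\lceil200/\epsilon\rceil$. We prove that for $8T^{\epsilon/2}\le\rho\le\varrho$ and $\eta$ small depending on $\kappa$,
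\begin{align}
A(\kappa,\rho)&\lesssim_\kappa\log T\,\big(1+B(\kappa,\rho/4)\big),\label{f1}\\
B(\kappa,\rho)&\lesssim_\kappa\rho^{-1/24}\log T\,\big(1+A(\kappa/2M,\rho/2)\big).\label{f2}
\end{align}
These imply $A(\kappa,\rho)\lesssim\log T+T^{-\epsilon/50}A(\kappa/2M,\rho/8)$. Since $A\lesssim T^{1/2}$, an iteration with $n_0$ steps bounds $A(\kappa_0,\varrho/2)$ and $A(\kappa_0/2M,\varrho/4)$ by $C\log T$. The lemma then follows from \eqref{f2}. Only finitely many values of $\kappa$ occur, so one choice of $\eta$ suffices.

\textbf{Step 1. Proof of \eqref{f1}.} Let $h=\Pi_\kappa\tilde\phi$, $H=\K h$ and $Z=h+i\omega^{-1}\partial_th$. Then $h=\Re Z$,
\[
(\partial_t+i\omega)Z=i\omega^{-1}H,
\]
and $Z$ decays rapidly as $t\to\pm\infty$. By \eqref{cut},
\[
\|\one_{r\ge\rho/4}H\|_\Y\lesssim1+B(\kappa,\rho/4),\qquad\|H\|_{L^1L^2}\lesssim T .
\]
Choose $c\in(0,c_0)$ such that $|\cc(\xi)-\beta|\le2c$ implies $\langle\xi\rangle|\cc(\xi)-\beta|\le\kappa/2$. Take a finite partition of unity $1=\mathsf m_0+\sum_i\mathsf m_i$ by symbols of order $0$, as follows. The symbol $\mathsf m_0$ is supported in the compact set $|\cc-\beta|\le2c$. On the support of $\mathsf m_i$, we have $|\cc-\beta|\ge c$ and the direction of $\cc-\beta$ is within $1/4$ of a unit vector $\mathbf e_i$.

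On the space-time spectrum of $\mathsf m_0Z$ we have $|\xi+\beta\tau|\ge\kappa$ and $|\xi-\beta\langle\xi\rangle|\le\kappa/2$. Hence $|\tau+\langle\xi\rangle|\ge\kappa/2$ there, and
\[
\mathsf m_0Z(t)=\int a(t-s)e^{-i(t-s)\omega}\omega^{-1}\mathsf m_0H(s)\,ds .
\]
Here $\hat a$ is a smooth function equal to $1/\tau$ for $|\tau|\ge\kappa/2$, so $a$ is bounded and rapidly decaying. Thus $\mathsf m_0Z$ is the convolution of $H$ with a bounded kernel which decays rapidly in $(t,x)$. By Young's inequality on unit time intervals, this convolution maps $\Y$ to $L^2L^8$. It is also almost local, so $\mathsf m_0Z$ obeys \eqref{f1}.

Now consider $\mathsf m_iZ$ at a point $(t,x)$ with $r\ge\rho$ and $(x-y(t))\cdot\mathbf e_i\ge0$. We use
\[
\mathsf m_iZ(t)=-i\int_t^\infty e^{i(s-t)\omega}\omega^{-1}\mathsf m_iH(s)\,ds .
\]
The part $\one_{r\ge\rho/4}H$ is handled by \eqref{lin2}. For the other part, let $s\ge t$ and $|x'-y(s)|\le\rho/4$. The cosine of the angle between $x-y(t)$ and $\cc-\beta$ is at least $-1/4$. So, for $\eta\le c/4$,
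\begin{align*}
|x-x'+(s-t)\cc|&\ge\tfrac12\big(r(t,x)+c(s-t)\big)-\eta(s-t)-\rho/4\\
&\ge\tfrac14\big(r(t,x)+c(s-t)\big).
\end{align*}
By \eqref{nonst}, this part is negligible in $L^2L^8$. At points where $(x-y(t))\cdot\mathbf e_i<0$, integrate from $-\infty$ instead. This proves \eqref{f1}.

\textbf{Step 2. Proof of \eqref{f2}.} We have $|f(\phi+g)-f(g)-f(\phi)|\lesssim(|\phi|+|g|)|\phi||g|$. Also, $\theta f(\phi)-f(\tilde\phi)$ is $O(|\phi|^3)$ and is supported in two unit time intervals. So \eqref{tri}, \eqref{facts} and \eqref{GN} give
\begin{equation}\label{f3}
\|\one_{r\ge\rho/2}(\theta G-f(\tilde\phi))\|_\Y\lesssim\rho^{-1/24}\log T .
\end{equation}
Let $\phi_0=\Sigma_{\kappa/2M}\tilde\phi$. By almost locality,
\[
\|\phi_0\|_\A\lesssim1,\qquad\|\one_{r\ge\rho/2}\phi_0\|_{L^\infty L^4}\lesssim\rho^{-1/24}.
\]
Therefore \eqref{tri} gives
\begin{equation}\label{f4}
\|\one_{r\ge\rho/2}(f(\tilde\phi)-f(\phi_0))\|_\Y\lesssim\rho^{-1/24}\log T\,A(\kappa/2M,\rho/2).
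\end{equation}

The function $\phi_0$ is an average of $\tilde\phi$ over hyperplanes. On a unit cube $\mathsf C$ of $\R^{1+3}$, the trace of $\tilde\phi$ on such a hyperplane has $L^2$ norm at most $C\|\tilde\phi\|_{L^2(\mathsf C)}^{1/2}\|\tilde\phi\|_{H^1(\mathsf C)}^{1/2}$. With \eqref{facts}, this shows that $\phi_0$ is bounded, and that $|\phi_0|\lesssim\rho^{-1/48}$ where $r\ge\rho/2$. Let $f_M$ be the Taylor polynomial of $f$ at $0$ of degree $M$. Then
\begin{equation}\label{f5}
\|\one_{r\ge\rho/2}(f(\phi_0)-f_M(\phi_0))\|_{L^1L^2}\lesssim T\rho^{-M/48}\le T^{-1}.
\end{equation}
Finally, the spectrum of $\phi_0$ lies in $|\xi+\beta\tau|\le\kappa/M$. So the spectrum of $f_M(\phi_0)$ lies in $|\xi+\beta\tau|\le\kappa$, and
\[
\Pi_\kappa(\theta G)=\Pi_\kappa\big(\theta G-f_M(\phi_0)\big).
\]
The function in parentheses is $O(T)$ in $L^1L^2$, and $\Pi_\kappa$ is almost local. Adding \eqref{f3}, \eqref{f4} and \eqref{f5} gives \eqref{f2}.
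\end{proof}

The consequence we need is that a fast wave acts on the soliton only through its values near the center. Let $I'=[T-\varrho,t_1+\varrho]$ and
\[
\mathcal M(\Psi)=\Big\|\sup_{|x-y(t)|\le2\varrho}\big(|\Psi|+|\partial_{t,x}\Psi|\big)\Big\|_{L^2(I')}.
\]

\begin{lem}\label{recep}
Let $\Psi=\Re e^{-it\omega}\varphi$, where $\|\varphi\|_{L^2}\lesssim1$ and $\hat\varphi$ is supported in $\{|\cc-\beta|\ge c_0,\ |\xi|\le2\varrho\}$. Then
\[
\Big|\iint G\,\Psi\Big|\lesssim T^{-\sigma}+\varrho^3\log T\;\mathcal M(\Psi).
\]
\end{lem}

\begin{proof}
Let $\zeta$ be the space-time mollification of $\one_{r\le\varrho}$ at scale $\varrho^{1/2}$, by a real kernel whose Fourier transform is smooth and supported in the ball of radius $\varrho^{-1/2}$. Then $\zeta$ and its derivatives are bounded. On $r\le\varrho/2$, the function $1-\zeta$ and its derivatives are negligible. On $r\ge2\varrho$, the function $\zeta$ and its derivatives are $O(r^{-n})$ for all $n$.

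By \eqref{shell}, the spectrum of $\Psi$ lies in $|\xi+\beta\tau|\ge c_0$. Hence $(1-\zeta)\Psi$ and $\K(\zeta\Psi)=[\K,\zeta]\Psi$ are invariant under $\Pi_{\kappa_0}$. Using \eqref{cut} and integrating by parts,
\begin{align*}
\iint G\Psi={}&\iint(1-\theta)G\Psi+\iint\Pi_{\kappa_0}(\theta G)\,(1-\zeta)\Psi\\
&+\iint\Pi_{\kappa_0}\tilde\phi\;[\K,\zeta]\Psi-\iint E\,\zeta\Psi .
\end{align*}
The first integral involves two unit time intervals. It is $O(\mathcal M(\Psi)+\varrho^{-1/24})$, by \eqref{duh} on $r\le\varrho$ and by Lemma \ref{decay} on $r\ge\varrho$. The second is $O(T^{-\sigma})$, by \eqref{lin1} and Lemma \ref{fast}. Up to negligible terms, the third is an integral over $t\in I'$ and $\varrho/2\le r\le2\varrho$. By Lemma \ref{fast} and H\"older's inequality, it is $O(\varrho^3\log T\,\mathcal M(\Psi))$. The last is $O(\varrho^{3/2}\mathcal M(\Psi))$, up to a negligible term.
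\end{proof}

\subsection{Proof of Proposition \ref{inter}}
Write $\mathcal I(h)=\iint G\,Xh$.

\smallskip
\textbf{Step 1. Reduction to a fast free wave.} Let $(t,x)$ be in the $j$-th tube with $t\in I$, and let $(s,x')$ be in the $k$-th tube with $s\ge t$. Since $|\beta_k-\beta|\ge20c_0$, \eqref{boot} gives
\begin{equation}\label{geo}
|x'-x-(s-t)\beta|\ge16c_0s .
\end{equation}
Let $T'=(1+2c_0)T$. On $I$, use \eqref{duh} to split $u_k=h_1+h_2+\psi$. The three terms are generated by the sources
\[
G_k^{\rm out},\qquad\one_{s<T'}G_k^{\rm in},\qquad\one_{s\ge T'}G_k^{\rm in}.
\]
The part of \eqref{duh} coming from an interval $[s_1,s_2]$, $s_1\ge t$, is the difference of the free evolutions of $\vec u_k(s_1)$ and $\vec u_k(s_2)$. It therefore has bounded energy. By \eqref{out}, the same holds with $G_k^{\rm in}$ in place of $G_k$. In particular $h_2$ and $\psi$ have bounded energy.

By \eqref{out} and \eqref{bil}, $\mathcal I(h_1)=O(T^{-\alpha})$. By \eqref{geo} and finite speed of propagation, $h_2$ vanishes near the $j$-th tube, so $\mathcal I(h_2)=O(T^{-\alpha})$ by \eqref{out}. The last term is a free wave:
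\[
\psi=\Re e^{-it\omega}\varphi,\qquad\varphi=\sum_{L}\varphi_L,\qquad\varphi_L=-i\int_L^{2L}e^{is\omega}\omega^{-1}G_k^{\rm in}(s)\,ds ,
\]
where $L=T',2T',4T',\dots$. By the remark above, $\|\varphi\|_{H^1}+\sup_L\|\varphi_L\|_{H^1}\lesssim1$.

Let $\mathsf b(\xi)=\mathsf p((\cc(\xi)-\beta)/c_0)$, which has compact support, and write
\[
\varphi=\mathsf b\varphi+P_{>\varrho}\varphi+(1-\mathsf b)P_{\le\varrho}\varphi .
\]
By \eqref{geo}, \eqref{nonst} and $\|G_k\|_{L^1}\lesssim1$, the wave with data $\mathsf b\varphi$ and its derivatives are negligible in the $j$-th tube. So it contributes $O(T^{-\alpha})$ to $\mathcal I$. The wave with data $P_{>\varrho}\varphi$ contributes $O(T^{-\sigma})$, by Lemma \ref{high} and \eqref{lin1}. For the third one, Lemma \ref{recep} applies to
\[
\Psi=\sum_L\Psi_L,\qquad\Psi_L=X\Re e^{-it\omega}(1-\mathsf b)P_{\le\varrho}\varphi_L .
\]
We have $\varrho^8=T^{\alpha/5}$. It is therefore enough to prove
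\begin{equation}\label{emis}
\mathcal M(\Psi_L)\lesssim\varrho^5L^{-\alpha/4}.
\end{equation}

\smallskip
\textbf{Step 2. The velocities lie near a curve.} The function $\Psi_L$ and its first derivatives have the form $\Re e^{-it\omega}\mathsf m\varphi_L$. Here $\mathsf m$ is supported in $\{|\cc-\beta|\ge c_0,\ |\xi|\le2\varrho\}$, and $\mathsf m$ and each of its derivatives are $O(\varrho^2)$. For $t\in I'$ and $s\in[L,2L]$ we have $s-t\sim L$. So the curve
\[
\Gamma_t=\Big\{\frac{y_k(s)-y(t)}{s-t}\ :\ L\le s\le2L\Big\}
\]
has length $O(1)$. Let $\mu=C_2L^{-\alpha}$ with $C_2$ large. If $|x-y(t)|\le2\varrho$ and $(s,x')$ is in the $k$-th tube, then $(x'-x)/(s-t)$ is within $\mu/2$ of $\Gamma_t$.

Mollify the indicator of the $2\mu$-neighborhood of $\Gamma_t$ at scale $\mu$, and compose it with $\cc$. This gives a symbol $\mathsf n_t(\xi)$ whose derivatives of order $n$ are $O(\mu^{-n})$. The Jacobian of $\cc$ is $\langle\xi\rangle^{-5}$, so
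\begin{equation}\label{vol}
|\operatorname{supp}(\mathsf n_t\mathsf m)|\lesssim\varrho^5\mu^2 .
\end{equation}
On the support of $1-\mathsf n_t$, we have $|x-x'+(s-t)\cc(\xi)|\gtrsim\mu L$. Each integration by parts in the kernel of $e^{i(s-t)\omega}\omega^{-1}(1-\mathsf n_t)\mathsf m$ thus gains a factor $(\mu^2L)^{-1}\lesssim L^{2\alpha-1}$. It follows that
\[
\big|e^{-it\omega}(1-\mathsf n_t)\mathsf m\varphi_L(x)\big|\lesssim L^{-10},\qquad t\in I',\quad|x-y(t)|\le2\varrho .
\]

\smallskip
\textbf{Step 3. Such waves cannot focus.} Let $x(t)$ be measurable, with $|x(t)-y(t)|\le2\varrho$. Define $\mathcal T:L^2(\R^3)\to L^2(I')$ by
\[
\mathcal T\varphi(t)=(e^{-it\omega}\mathsf n_t\mathsf m\varphi)(x(t)).
\]
Up to a constant, the kernel of $\mathcal T\mathcal T^*$ is
\[
\mathsf k(t,t')=\int e^{i(x(t)-x(t'))\cdot\xi-i(t-t')\langle\xi\rangle}\,\mathsf n_t\mathsf n_{t'}|\mathsf m|^2\,d\xi .
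\]
By \eqref{vol}, $|\mathsf k|\lesssim\varrho^9\mu^2$. Suppose $|t-t'|\ge\mu^{-3/2}$, which is much larger than $\varrho$. Then the gradient of the phase has size at least
\[
(c_0-\eta)|t-t'|-4\varrho\gtrsim|t-t'| .
\]
Each integration by parts gains $(\mu|t-t'|)^{-1}\le|t-t'|^{-1/3}$, so $|\mathsf k|\lesssim\varrho^9\mu^2|t-t'|^{-2}$. Schur's test gives $\|\mathcal T\|^2\lesssim\varrho^9\mu^{1/2}$, uniformly in the choice of $x(t)$. Together with Step 2 and $\|\varphi_L\|_{L^2}\lesssim1$, this proves \eqref{emis}, and hence Proposition \ref{inter}. \qed

\section{Proof of Theorem \ref{main}}\label{s5}

Let $S_n\to+\infty$, and let $u^n$, $y_j^n$ be given by Proposition \ref{approx} on $[T_0,S_n]$. The functions $\vec u^n$ are uniformly bounded in $\mathcal H$ and, by the equation, uniformly Lipschitz in time with values in $L^2\times H^{-1}$. The curves $y_j^n$ are uniformly Lipschitz, and bounded at time $T_0$.

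Along a subsequence, $y^n_j\to y_j$ locally uniformly, and $\vec u^n(t)\rightharpoonup\vec u(t)$ weakly in $\mathcal H$ for every $t\ge T_0$. By Rellich's theorem, $f(u^n(t))\to f(u(t))$ in $L^1_{\rm loc}$. So $u$ solves \eqref{NLKG} in the sense of distributions. Since $f(u)\in L^\infty L^2$, we have $\vec u\in C([T_0,\infty),\mathcal H)$. Weak lower semicontinuity of the norm gives
\[
\Big\|\vec u(t)-\vec w(t)-\sum_jR_j(\cdot-y_j(t))\Big\|\le C\delta(t),\qquad t\ge T_0,
\]
and $|\dot y_j-\beta_j|\le C\delta$ almost everywhere.

Replace $y_j(t)$ by $\int_t^{t+1}y_j(s)\,ds-\beta_j/2$. This changes $y_j$ by $O(\delta(t))$, and produces a $C^1$ curve whose derivative tends to $\beta_j$. Finally $\|\vec w(t)-\vec v(t)\|\to0$ by \eqref{w}, and the theorem follows. \qed

\begin{thebibliography}{99}

\bibitem{BGL} J. Bellazzini, M. Ghimenti and S. Le Coz, \emph{Multi-solitary waves for the nonlinear Klein-Gordon equation}, Comm. Partial Differential Equations 39 (2014).

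\bibitem{CJ} G. Chen and J. Jendrej, \emph{Asymptotic stability and classification of multi-solitons for Klein-Gordon equations}, arXiv:2301.10279.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).

\bibitem{C1} R. C\^ote, \emph{Construction of solutions to the subcritical gKdV equations with a given asymptotical behavior}, J. Funct. Anal. 241 (2006).

\bibitem{C2} R. C\^ote, \emph{Construction of solutions to the $L^2$-critical KdV equation with a given asymptotic behaviour}, Duke Math. J. 138 (2007).

\bibitem{CM} R. C\^ote and Y. Martel, \emph{Multi-travelling waves for the nonlinear Klein-Gordon equation}, Trans. Amer. Math. Soc. 370 (2018); corrected version, arXiv:1612.02625.

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).

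\bibitem{CMu} R. C\^ote and C. Mu\~noz, \emph{Multi-solitons for nonlinear Klein-Gordon equations}, Forum Math. Sigma 2 (2014); arXiv:1210.7953.

\bibitem{En} V. Enss, \emph{Asymptotic completeness for quantum mechanical potential scattering I}, Comm. Math. Phys. 61 (1978).

\bibitem{Fr} X. Friederich, \emph{On existence and uniqueness of asymptotic $N$-soliton-like solutions of the nonlinear Klein-Gordon equation}, arXiv:2106.01106.

\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves}, Int. Math. Res. Not. (2004).

\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989).

\bibitem{MNO} S. Machihara, K. Nakanishi and T. Ozawa, \emph{Small global solutions and the nonrelativistic limit for the nonlinear Dirac equation}, Rev. Mat. Iberoam. 19 (2003).

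\bibitem{RSS} I. Rodnianski, W. Schlag and A. Soffer, \emph{Dispersive analysis of charge transfer models}, Comm. Pure Appl. Math. 58 (2005).

\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999).

\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).

\bibitem{We} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985).

\end{thebibliography}

\end{document}
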